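\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\Tbar{\overline{\mathcal T}}
\def\G{\Gamma}
\def\PML{{\mathcal{PML}}}
\def\orb{\mathrm{orb}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

\begin{document}

\title{On the algebraicity of surface bundles over algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we classify the non-elementary homomorphisms from the fundamental group of a smooth complex quasi-projective variety $T$ to a mapping class group $\G_{g,n}$. Such a homomorphism either comes from a map of $T$ onto a curve or is, up to orientation, the monodromy of an algebraic family of curves over $T$. No condition is imposed at infinity. This is a topological form of the anabelian Hom-conjecture for $\M_{g,n}$. It follows that only finitely many of these homomorphisms, up to conjugacy, do not come from curves, and that the Miller--Morita--Mumford classes of every oriented surface bundle of genus at least two over $T$ are algebraic.
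\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n>0$. Write $\G_{g,n}$ for its mapping class group, with the punctures fixed individually. This is the fundamental group of the complex moduli stack $\M_{g,n}$. Hubbard \cite{Hu} and Earle and Kra \cite{EK} found the sections of the universal curves by Teichm\"uller theory. Hain \cite{Hain} recovered them from the fundamental groups, and Watanabe \cite{Wat} did the same for the universal hyperelliptic curves. Recently Luo and Watanabe \cite{LW} proved the section conjecture for the generic pointed curves of genus $g\geq 3$.

In all of these works the family of curves is given in advance, and the question is whether a lift of its monodromy from $\G_g$ to $\G_{g,1}$ is geometric. Grothendieck \cite{Gro} expected more: the moduli stacks should themselves be anabelian, so that every suitable homomorphism into their fundamental groups is geometric. We will answer this question for topological fundamental groups, over an arbitrary base.

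Throughout, $T$ is a smooth connected quasi-projective variety over $\C$. A homomorphism $\rho:\pi_1(T)\to\G_{g,n}$ is \emph{non-elementary} if its image contains two independent pseudo-Anosov elements. Equivalently, the image is not virtually cyclic and preserves no nonempty multicurve \cite{Iv,MP}. A \emph{pencil} on $T$ is a surjective morphism $f:T\to B$ to a smooth curve whose general fiber $F$ is connected. We say that $\rho$ is \emph{fibered} if $\rho(\pi_1(F))$ is finite for some pencil. Since an affine curve has a free fundamental group, fibered homomorphisms are in general not algebraic. Our first result says that they are the only exceptions. The words ``up to orientation'' mean after conjugation by a mapping class that may reverse the orientation of $S$.

\begin{bigtheorem}\label{main}
Let $\rho:\pi_1(T)\to\G_{g,n}$ be non-elementary. Then exactly one of the following holds.
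\begin{enumerate}
\item $\rho$ is fibered.
\item Up to orientation, $\rho$ is induced by a morphism $T\to\M_{g,n}$ whose image has dimension at least two.
\end{enumerate}
\end{bigtheorem}

This is the counterpart for mapping class groups of the theorem of Corlette and Simpson \cite{CS} on local systems of rank two. The closest earlier result, and the analytic basis of our proof, is the rigidity theorem of Daskalopoulos and Mese \cite{DM}. It produces a holomorphic or antiholomorphic map to Teichm\"uller space under two analytic hypotheses: there is an equivariant harmonic map of finite energy, and it has real rank at least three somewhere. We show that if either hypothesis fails, then $\rho$ is fibered. For projective $T$ the first hypothesis is automatic, and harmonic maps of rank two are classical \cite{JY,CT}. The new work therefore concerns open varieties, which include the moduli spaces and configuration spaces.

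Our second result concerns the monodromy at infinity. Let $\overline T$ be a smooth projective compactification of $T$ whose boundary $D$ is a divisor with simple normal crossings. A \emph{meridian} is an element of $\pi_1(T)$ that is freely homotopic to a small positive loop around a component of $D$. A mapping class is \emph{pseudo-periodic} if some positive power of it is a multitwist, possibly trivial. For an algebraic family, the monodromy theorem says that the meridians act pseudo-periodically. We prove this directly for topological bundles, and it is the first step toward Theorem \ref{main}.

\begin{bigtheorem}\label{infinity}
If $\rho:\pi_1(T)\to\G_{g,n}$ is non-elementary and not fibered, then $\rho(\mu)$ is pseudo-periodic for every meridian $\mu$.
\end{bigtheorem}

Parshin and Arakelov proved that there are only finitely many non-isotrivial algebraic families of curves of given genus over a given curve. Our third result is a finiteness theorem of the same kind for topological bundles. It also shows that compatibility with the Galois action, which is a hypothesis in Grothendieck's conjecture, is a conclusion here.

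\begin{bigtheorem}\label{finite}
There are only finitely many conjugacy classes of non-elementary homomorphisms $\pi_1(T)\to\G_{g,n}$ that are not fibered. If $T$ is defined over a field $k\subset\C$, then each of them is, up to orientation, the monodromy of a family of curves defined over a finite extension of $k$.
\end{bigtheorem}

In the last section we treat homomorphisms with arbitrary image and show that their Miller--Morita--Mumford classes are algebraic. All of our results concern discrete groups. We do not prove Grothendieck's conjecture for continuous homomorphisms into the profinite completion of $\G_{g,n}$.

\section{A review of the harmonic map approach and an outline for the quasi-projective case}\label{review}
Let $\T$ be the Teichm\"uller space of $S$ with its Weil--Petersson metric. This metric is K\"ahler and real analytic, and it has negative sectional curvature. Its completion $\Tbar$ is a CAT(0) space. It is a union of strata indexed by the multicurves on $S$, and a multitwist along a multicurve fixes the corresponding stratum pointwise. See \cite{DW,DM} for these facts. We will use the following theorem.

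\begin{theorem}[{\cite[Thm.~1.2]{DM}, \cite{DW}, \cite{KS}}]\label{DMthm}
Let $X$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group, and let $\rho:\pi_1(X)\to\G_{g,n}$ be non-elementary. Suppose that there is a $\rho$-equivariant map $\widetilde X\to\Tbar$ of finite energy. Then there is a $\rho$-equivariant pluriharmonic map $u:\widetilde X\to\T$. If $du$ has real rank at least three at some point, then $u$ is holomorphic or antiholomorphic.
\end{theorem}

The statement is assembled as follows. A finitely generated non-elementary group acts on $\Tbar$ properly in the sense of Korevaar and Schoen \cite{DW}. Hence there is an equivariant harmonic map of finite energy \cite[Thm.~2.1.3, Rem.~2.1.5]{KS}. By \cite[Thm.~1.2]{DM}, it is a pluriharmonic map into a single stratum, and it satisfies the last assertion. This stratum is invariant under $\rho$, so it is $\T$.

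There are two obstacles to applying Theorem \ref{DMthm} to $T$. The first is that a meridian may have a pseudo-Anosov component, which forces infinite energy. Maps of infinite energy are studied in the preprint \cite{DM2}, but we will not need them. Instead, in Section \ref{nef} we use the stretch factors of the meridians as the coefficients of a nef divisor supported on $D$. Residual finiteness of $\G_{g,n}$ gives three disjoint divisors of this kind on a finite cover, and a theorem of Totaro \cite{Tot} turns them into a pencil. Loray, Pereira, and Touzet \cite{LPT} used this strategy for linear representations of rank two. In our case a meridian can have several pseudo-Anosov components, and commuting meridians can be supported on different subsurfaces. We deal with this by attaching a divisor to each orbit of laminations.

The second obstacle is that $u$ may have rank two. Its general fibers are then complex hypersurfaces, but on an open variety they are not compact, and a priori they are not algebraic. In Section \ref{ranktwo} we construct a Hausdorff Riemann surface through which the map factors, using only real analyticity. A theorem of Arapura \cite{Ara} then supplies the pencil.

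\section{Mapping class groups and laminations}\label{mcg}
We recall some facts from Nielsen--Thurston theory; see \cite{Iv,MP}. Let $\G[3]$ be the kernel of the action of $\G_{g,n}$ on $H_1(S,\Z/3\Z)$. It is torsion free and residually finite \cite{Gros,Iv}. If an element of $\G[3]$ preserves a multicurve, then it preserves each curve together with its two sides, and each complementary component. The mapping class that it induces on a component is trivial or of infinite order. Here the boundary curves of a component are regarded as punctures.

Let $\PML$ be the space of projective measured laminations on $S$. A pseudo-Anosov element $f$ acts on $\PML$ with source-sink dynamics, and the stabilizers of its fixed points $f^{\pm}$ are virtually cyclic. A non-elementary group contains infinitely many pairwise independent pseudo-Anosov elements, and it has no finite orbit in $\PML$. Its subgroups of finite index and its infinite normal subgroups are non-elementary.

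Let $\cL\subset\PML$ be the set of attracting laminations of pseudo-Anosov maps of connected essential subsurfaces of $S$, including $S$ itself. Each $\lambda\in\cL$ fills a unique subsurface $S_\lambda$. Denote by $H_\lambda$ the stabilizer of $\lambda$ in $\G[3]$. The restriction of $H_\lambda$ to $S_\lambda$ is infinite, torsion free, and virtually cyclic, and hence is infinite cyclic. Restriction therefore defines a surjection
$$\tau_\lambda:H_\lambda\to\Z.$$
We choose its sign so that it is positive on the elements for which $\lambda$ is attracting. Then $\tau_{h\lambda}(hfh^{-1})=\tau_\lambda(f)$ for $h\in\G[3]$. For $f\in\G[3]$, set
$$L(f)=\{\lambda\in\cL \mid f\in H_\lambda \text{ and } \tau_\lambda(f)>0\}.$$
This is the finite set of attracting laminations of the pseudo-Anosov components of $f$. It is empty if and only if $f$ is a multitwist.

\begin{lemma}\label{centralizer}
\begin{enumerate}
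\item If $f,h\in\G[3]$ commute and $\lambda\in L(f)$, then $h\in H_\lambda$.
\item For each $\lambda\in\cL$, there is $\phi_\lambda\in\G[3]$ whose centralizer in $\G[3]$ is $H_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the element $h$ preserves the canonical reduction system of $f$, and hence each pseudo-Anosov component. It also preserves $L(f)$, which has one element on each of these components. Thus it fixes $\lambda$.

For (2), let $\phi_\lambda\in H_\lambda$ be supported on $S_\lambda$ with $\tau_\lambda(\phi_\lambda)>0$. Its centralizer is contained in $H_\lambda$ by (1). Conversely, write $h\in H_\lambda$ as $h_1h_2$, with $h_1$ supported on $S_\lambda$ and $h_2$ supported on the complement. Then $h_2$ commutes with $\phi_\lambda$. The elements $h_1$ and $\phi_\lambda$ lie in a central extension of a cyclic group by the twists about $\partial S_\lambda$. Such an extension is abelian.
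\end{proof}

Since $H_\lambda$ centralizes $\phi_\lambda$, we may choose these elements so that $\phi_{h\lambda}=h\phi_\lambda h^{-1}$ for all $h\in\G[3]$. We fix such a choice.

\begin{lemma}\label{commute}
If $f,f'\in\G[3]$ commute, $\lambda\in L(f)$, and $\lambda'\in L(f')$, then $\phi_\lambda$ and $\phi_{\lambda'}$ commute.
\end{lemma}
\begin{proof}
By Lemma \ref{centralizer}, the element $f'$ lies in $H_\lambda$ and so commutes with $\phi_\lambda$. Applying the lemma again, we find that $\phi_\lambda$ lies in $H_{\lambda'}$ and so commutes with $\phi_{\lambda'}$.
\end{proof}

\begin{proposition}\label{three}
Let $G\subset\G[3]$ be non-elementary and let $\lambda\in\cL$. There are a normal subgroup $G'$ of finite index in $G$ and three $G'$-orbits $O_1,O_2,O_3$ in $G\lambda$ with the following property. If $f,f'\in\G[3]$ commute, $L(f)$ meets $O_k$, and $L(f')$ meets $O_l$, then $k=l$.
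\end{proposition}
\begin{proof}
If $\phi_\lambda$ fixes $h^+$ for a pseudo-Anosov element $h$, then $\phi_\lambda$ and $h$ have a common nontrivial power. We may therefore choose a pseudo-Anosov element $h\in G$ such that $\phi_\lambda h^+\neq h^+$ and $h^-\neq\lambda$. Since $h^m\lambda\to h^+$, there is $m_0>0$ such that $\phi_\lambda$ does not fix $h^m\lambda$ for any $m\geq m_0$. Set $\lambda_k=h^{km_0}\lambda$ for $k=1,2,3$. By Lemma \ref{centralizer}, no two of the elements $\phi_{\lambda_k}$ commute.

Choose a finite quotient $Q$ of $\G[3]$ in which their three commutators are nontrivial. Let $G'$ be the kernel of $G\to Q$, and set $O_k=G'\lambda_k$. For $\nu\in O_k$, the elements $\phi_\nu$ and $\phi_{\lambda_k}$ have the same image in $Q$. Thus $\phi_\nu$ and $\phi_{\nu'}$ do not commute when $\nu\in O_k$, $\nu'\in O_l$, and $k\neq l$. The result follows from Lemma \ref{commute}.
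\end{proof}

\section{Pencils and fibered homomorphisms}
Let $f:T\to B$ be a pencil with general fiber $F$. Give each point of $B$ the greatest common divisor of the multiplicities of the components of its fiber. With this orbifold structure there is the standard exact sequence
\begin{equation}\label{orb}
\pi_1(F)\to\pi_1(T)\to\pi_1^\orb(B)\to1.
\end{equation}
By a \emph{surface group} we mean a finitely generated group that is the fundamental group of an orientable surface, closed or not. The group $\pi_1^\orb(B)$ contains a surface group of finite index.

\begin{proposition}\label{fibered}
For a non-elementary homomorphism $\rho:\pi_1(T)\to\G_{g,n}$, the following are equivalent.
\begin{enumerate}
\item $\rho$ is fibered.
\item The pullback of $\rho$ to some connected finite \'etale cover of $T$ is fibered.
\item The restriction of $\rho$ to some subgroup of finite index factors through a surface group.
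\end{enumerate}
\end{proposition}
\begin{proof}
A fibered homomorphism stays fibered on every connected finite \'etale cover, by Stein factorization of the composite map to $B$. On a cover where $\rho$ takes values in $\G[3]$, it is trivial on the general fiber. Thus (1) implies (3) by \eqref{orb}.

Assume (3). After passing to a cover, $\rho$ factors through a surjection $\psi:\pi_1(T)\to\Lambda$ onto a nonabelian surface group. Since $\Lambda$ has negative Euler characteristic, $H^1(\Lambda,\C_\chi)\neq0$ for every character $\chi$. Hence the characters of $\Lambda$ pull back to a torus of positive dimension in
$$\{\chi\in\operatorname{Hom}(\pi_1(T),\C^\times)\mid H^1(T,\C_\chi)\neq0\}.$$
By Arapura's theorem \cite[\S V.1]{Ara}, each positive-dimensional irreducible component of this set through the trivial character equals $f^*\operatorname{Hom}(\pi_1(B),\C^\times)$ for a pencil $f:T\to B$. So there is a pencil with $\psi(\pi_1(F))\subset[\Lambda,\Lambda]$. The group $\psi(\pi_1(F))$ is then a finitely generated normal subgroup of infinite index in a nonabelian surface group, and hence is trivial. This proves (2).

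Assume (2). We may suppose that the cover $T'\to T$ is Galois. Let $f_1$ and $f_2$ be pencils on $T'$ whose general fibers $F_1$ and $F_2$ have finite monodromy. If $f_2$ were nonconstant on $F_1$, then $\pi_1(F_1)$ would have an image of finite index in $\pi_1(T')/\pi_1(F_2)$ by \eqref{orb}, and $\rho$ would have finite image. Thus the pencil $T'\to B$ is unique up to isomorphism. The Galois group $\Delta$ therefore acts on $B$, and we obtain a pencil $T\to B/\Delta$. Its general fiber has $F_1$ as a finite \'etale cover, and so has finite monodromy.
\end{proof}

\section{Monodromy at infinity and nef divisors}\label{nef}
\subsection{The divisor of an orbit of laminations}
In this subsection, assume that $\dim T=2$ and that $G=\rho(\pi_1(T))$ is contained in $\G[3]$. Let $D_1,\ldots,D_r$ be the components of $D$. For $\mu\in\pi_1(T)$, we abbreviate $L(\rho(\mu))$ and $\tau_\lambda(\rho(\mu))$ to $L(\mu)$ and $\tau_\lambda(\mu)$. For a $G$-orbit $O\subset\cL$, define the effective divisor
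$$E_O=\sum_i a_iD_i,\qquad a_i=\sum_{\lambda\in L(\mu_i)\cap O}\tau_\lambda(\mu_i),$$
where $\mu_i$ is a meridian of $D_i$. The integer $a_i$ does not depend on the choice of $\mu_i$, since $O$ is $G$-invariant.

A point of $D_i\cap D_j$ determines a commuting pair of meridians of $D_i$ and $D_j$, up to simultaneous conjugation. We call it the \emph{local pair} at that point.

\begin{proposition}\label{nefprop}
We have $E_O\cdot D_i\geq0$ for all $i$, so that $E_O$ is nef. If $E_O\cdot D_i=0$, then
$$L(\mu_j)\cap O\subset L(\mu_i)\cap O$$
for every local pair $(\mu_i,\mu_j)$ at a point of $D_i\cap D_j$.
\end{proposition}
\begin{proof}
Remove from $D_i$ a small disk around each point $p$ where it meets another component. Let $P\subset T$ be the boundary circle bundle of a tubular neighborhood of what remains. Its fiber $\mu_i$ is central in $\pi_1(P)$. For each $p$, there is $\mu_p\in\pi_1(P)$ such that $(\mu_i,\mu_p)$ is the local pair at $p$. In $H_1(P,\Z)$ we have the plumbing relation \cite{Mum}
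\begin{equation}\label{plumb}
(D_i\cdot D_i)\,\mu_i+\sum_p\mu_p=0.
\end{equation}
Set $A=L(\mu_i)\cap O$ and $A_p=L(\mu_p)\cap O$. For $\lambda\in A$, Lemma \ref{centralizer} gives $\rho(\pi_1(P))\subset H_\lambda$, so we may apply $\tau_\lambda$ to \eqref{plumb}. Summing over $A$, we get
$$a_i(D_i\cdot D_i)=-\sum_p\sum_{\lambda\in A}\tau_\lambda(\mu_p).$$
It follows that
$$E_O\cdot D_i=\sum_p\Big(\sum_{\lambda\in A_p\setminus A}\tau_\lambda(\mu_p)-\sum_{\lambda\in A\setminus A_p}\tau_\lambda(\mu_p)\Big).$$
By the definition of $A_p$, we have $\tau_\lambda(\mu_p)>0$ in the first inner sum and $\tau_\lambda(\mu_p)\leq0$ in the second. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{infinity}}
We will use the following result.

\begin{theorem}[{\cite[Thm.~2.1]{Tot}}]\label{totaro}
Let $E_1,E_2,E_3$ be pairwise disjoint, nonzero, connected effective divisors on a smooth complex projective variety, whose rational cohomology classes are proportional. Then there is a morphism with connected fibers onto a smooth curve such that each $E_k$ is a rational multiple of a fiber.
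\end{theorem}

Suppose that $\rho$ is non-elementary and that $\rho(\mu)$ is not pseudo-periodic for some meridian $\mu$. We must show that $\rho$ is fibered. This is trivial if $\dim T=1$. If $\dim T>2$, a general complete intersection surface in $\overline T$ meets every component of $D$ transversally, and its intersection with $T$ has the same fundamental group as $T$ \cite{GM}. By Proposition \ref{fibered}(3), we may therefore assume that $\dim T=2$.

The same proposition allows us to pass to a finite \'etale cover $T'$. We choose its compactification so that it maps to $\overline T$. Then every meridian of $T$ has a positive power that is a meridian of $T'$, and taking a positive power does not change $L(\mu)$. We first arrange that $G\subset\G[3]$ and choose $\lambda\in L(\mu)$. Every element of $G\lambda$ lies in $L(\mu')$ for a conjugate $\mu'$ of $\mu$. We then pass to the cover defined by the subgroup $G'$ of Proposition \ref{three}, and call it $T$ again.

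The three divisors $E_{O_k}$ are now nonzero. Their supports are pairwise disjoint. Indeed, suppose that a component of $E_{O_k}$ equals or meets a component of $E_{O_l}$. These components have commuting meridians, so $k=l$ by Proposition \ref{three}.

Let $E_k$ be a connected component of $E_{O_k}$. It is nef by Proposition \ref{nefprop}. Since $E_k\cdot E_l=0$ for $k\neq l$, the Hodge index theorem shows that the classes of the $E_k$ are proportional and that $E_k^2=0$. By Theorem \ref{totaro}, the support of $E_1$ is a fiber of a morphism $\bar f:\overline T\to\overline B$ with connected fibers. Its restriction to $T$ is a pencil onto its image.

It remains to compute the monodromy of the general fiber $F$. Since $E_1$ is nef and $E_1^2=0$, we have $E_{O_1}\cdot D_i=E_1\cdot D_i=0$ for each component $D_i$ of $E_1$. Applying Proposition \ref{nefprop} to both branches, we obtain
\begin{equation}\label{agree}
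L(\mu_i)\cap O_1=L(\mu_j)\cap O_1
\end{equation}
for the local pair at each node of the support of $E_1$.

Let $W=\bigcup W_i$ be a plumbing of tubular neighborhoods of the components of $E_1$. Each connected component of the preimage of $W_i\cap T$ in the universal cover $\widetilde T$ has a distinguished meridian $\mu_i$, namely the deck transformation given by the fiber circle. Assign to this component the nonempty finite set $L(\mu_i)\cap O_1$. By \eqref{agree}, these assignments agree on overlaps. They define an equivariant locally constant function on the preimage of $W\cap T$. Hence $\rho(\pi_1(W\cap T))$ has a finite orbit in $\PML$.

The fibers of $\bar f$ near $E_1$ lie in $W$, so $\rho(\pi_1(F))$ also has a finite orbit in $\PML$. It is a normal subgroup of a non-elementary group by \eqref{orb}, and therefore it is finite. This completes the proof. \qed

\section{Pluriharmonic maps of rank two}\label{ranktwo}
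In this section neither the domain nor the target is assumed to be compact or complete. For compact domains, results of this type are in \cite{JY,CT}; see also \cite{Sag} for a related factorization theorem for harmonic maps of surfaces.

\begin{lemma}\label{quotient}
Let $N$ be a countable disjoint union of disks in $\C$, and let $v:N\to M$ be a real analytic map to a real analytic manifold that is an immersion on a dense open set. Let $R$ be the union of all germs of complex curves in $N\times N$ that are contained in
$$E=\{(z,z')\mid v(z)=v(z')\}.$$
Then $R$ is an equivalence relation, and $N/R$ is a Hausdorff Riemann surface.
\end{lemma}
\begin{proof}
Since $v$ is nowhere locally constant, both projections are nonconstant on each complex curve in $E$. Two such germs, through $(z,z')$ and through $(z',z'')$, can therefore be parametrized so that their middle coordinates agree. This gives a germ through $(z,z'')$. Thus $R$ is transitive, and it is clearly reflexive and symmetric.

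Firstly, we claim that $R$ is a closed complex analytic curve. We work near a point of $E$, taken as the origin. In analytic coordinates on $M$, write $v(z)=V(z,\bar z)$ and $v(z')=V'(z',\bar z')$ with $V$ and $V'$ holomorphic. Set
$$E_\C=\{(z,z',w,w')\mid V(z,w)=V'(z',w')\},$$
and let $\pi$ be the projection to $(z,z')$. If $C\subset E$ is an irreducible germ of a complex curve, then $C\times\overline C\subset E_\C$ by the identity theorem. At a general point of $C\times\overline C$, the map $V'$ is an immersion, so $E_\C$ has dimension at most two there. Hence $C\times\overline C$ lies in a two-dimensional irreducible component $Z$ of $E_\C$ on which $\pi$ has generic rank one. All fibers of $\pi|_Z$ then have pure dimension one. By Remmert's rank theorem \cite[V.6]{Loj}, each point of $Z$ has a neighborhood that $\pi$ maps onto a locally closed analytic curve. Only finitely many components $Z$ come near the origin. It follows that, near the origin, $R$ is contained in the germ of a single analytic curve. A branch of this curve that has an open subset in $E$ lies entirely in $E$, because $v$ is real analytic. So $R$ is locally a union of such branches, and the claim holds.

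The projections $R\to N$ are open, so the quotient map $N\to N/R$ is open. Since $R$ is closed, $N/R$ is Hausdorff.

Secondly, we construct charts. Let $z$ be a coordinate centered at a point of $N$, and consider the germ of $R$ at $(0,0)$. On each branch we have $|z'|\asymp|z|^q$ for some rational $q>0$. By transitivity, the finite set of these exponents is closed under multiplication, so every $q$ equals $1$. Let $d$ be the degree of the germ over the first factor. Each small $z\neq0$ is equivalent to exactly $d$ points $z'_1,\ldots,z'_d$ of a fixed small disk. The function
$$\varphi(z)=z'_1\cdots z'_d$$
is holomorphic, vanishes to order $d$ at $0$, and is constant on equivalence classes near $0$. Its fibers near $0$ are therefore exactly the classes, and $\varphi$ induces a chart on $N/R$. If $(a(t),b(t))$ parametrizes a branch of $R$, then the transition function between two charts $\varphi_1$ and $\varphi_2$ takes $\varphi_1(a(t))$ to $\varphi_2(b(t))$. Hence it is holomorphic.
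\end{proof}

\begin{proposition}\label{factor}
Let $X$ be a connected complex manifold and $M$ a real analytic Riemannian manifold of negative sectional curvature. Let $u:X\to M$ be a pluriharmonic map such that the maximal real rank of $du$ is two. Then $u_*:\pi_1(X)\to\pi_1(M)$ factors through the fundamental group of a Riemann surface.
\end{proposition}
\begin{proof}
In local holomorphic coordinates, pluriharmonicity means that $\nabla_{\bar a}\partial_bu=0$ for all $a$ and $b$. In particular $u$ is harmonic for the flat metric in these coordinates, and so it is real analytic. Thus $du$ has rank two on a dense open set.

Let $K$ be the curvature tensor of $M$. Differentiating the equation gives
$$K(\partial_{\bar a}u,\partial_{\bar c}u)\,\partial_bu=0.$$
If $du(T^{1,0}_xX)$ had complex dimension two, then it would be the complexification of the real plane $du(T_xX)$, and this plane would have curvature zero. Hence $\partial u$ has complex rank at most one everywhere. It follows that the $(0,2)$-part of the curvature of $u^*TM\otimes\C$ vanishes. So $\nabla^{0,1}$ makes this bundle holomorphic, and $\partial u$ is a holomorphic $1$-form with values in it.

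The kernel of $\partial u$ defines a holomorphic hyperplane field on an open set $U\subset X$ whose complement is analytic of codimension at least two. This field is annihilated by $du$. It equals $\ker du$ on a dense open set, and hence it is integrable. Cover $U$ by countably many foliation charts, and let $N$ be the disjoint union of their transversal disks. Then $u$ induces a map $v:N\to M$ as in Lemma \ref{quotient}. The graphs of the transition maps between transversals are complex curves in $E$, and so they lie in $R$. Thus $u|_U$ factors continuously as
$$U\to N/R\to M.$$
Since $\pi_1(U)=\pi_1(X)$, we are done.
\end{proof}

\section{The algebraicity of surface bundles}
In this section, we prove Theorems \ref{main} and \ref{finite}. Give $T$ a K\"ahler metric of Poincar\'e type along $D$ \cite{CG}. It is complete, has finite volume, and is bounded below by the restriction of a smooth metric on $\overline T$.

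\begin{lemma}\label{energy}
If $\rho(\mu)$ is pseudo-periodic for every meridian $\mu$, then there is a $\rho$-equivariant map $\widetilde T\to\Tbar$ of finite energy.
\end{lemma}
\begin{proof}
Cover $\overline T$ by finitely many polydisks $V_a$ in which $D$ is a union of coordinate hyperplanes. The group $\pi_1(V_a\cap T)$ is generated by commuting meridians. A subgroup of finite index in it acts by multitwists along one multicurve, and so fixes a point of $\Tbar$. Since $\Tbar$ is a complete CAT(0) space, the whole group fixes a point. Hence there is a locally constant equivariant map $s_a$ from the preimage of $V_a\cap T$ in $\widetilde T$ to $\Tbar$.

Let $\{\chi_a\}$ be a smooth partition of unity on $\overline T$ with $\chi_a$ compactly supported in $V_a$. Define $s(x)$ to be the barycenter of the measure $\sum_a\chi_a(x)\delta_{s_a(x)}$. This map is equivariant. The distance between $s_a$ and $s_b$ is a locally constant function on $V_a\cap V_b\cap T$. It extends to a locally constant function on $V_a\cap V_b$, and so it is bounded on the intersection of the supports of $\chi_a$ and $\chi_b$. The barycenter is $1$-Lipschitz for the Wasserstein distance \cite{St}. Therefore $s$ is Lipschitz for the smooth metric on $\overline T$, and hence for the Poincar\'e metric. Since the volume is finite, so is the energy.
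\end{proof}

The next lemma is well known.

\begin{lemma}\label{borel}
A $\rho$-equivariant holomorphic map $\widetilde T\to\T$ is induced by a morphism $T\to\M_{g,n}$. If $\rho$ has finite image, the map is constant.
\end{lemma}
\begin{proof}
There is a finite \'etale cover $\M'$ of $\M_{g,n}$ that is a variety and has a quasi-finite morphism to a fine moduli space $\A$ of principally polarized abelian varieties. It is obtained from the Jacobians of Galois covers of genus at least two branched at the marked points. By \'etale descent, we may replace $T$ by a finite cover and assume that we have a holomorphic map $T\to\M'$. The composite $T\to\A$ is algebraic by Borel's theorem \cite{Bor}. The graph of $T\to\M'$ is a closed irreducible analytic subset of $T\times_\A\M'$ of maximal dimension. Hence it is an irreducible component and is algebraic. The second assertion holds because $\T$ is a bounded domain and bounded holomorphic functions on a quasi-projective variety are constant.
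\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\rho$ is non-elementary and not fibered. By Theorem \ref{infinity} and Lemma \ref{energy}, we may apply Theorem \ref{DMthm}. Let $u:\widetilde T\to\T$ be the resulting pluriharmonic map, and let $r$ be the maximal real rank of $du$.

If $r\leq1$, then $u$ is constant or maps into a geodesic \cite{Sam}. The image of $\rho$ acts properly discontinuously and isometrically on this point or geodesic, so it is virtually cyclic. This is impossible.

If $r=2$, pass to the finite cover $T'$ with fundamental group $\rho^{-1}(\G[3])$. Then $u$ descends to a map from $T'$ to the manifold $\G[3]\backslash\T$. By Proposition \ref{factor}, the restriction of $\rho$ to $\pi_1(T')$ factors through a finitely generated subgroup of the fundamental group of a Riemann surface. Such a subgroup is a surface group. By Proposition \ref{fibered}, $\rho$ is fibered, contrary to our assumption.

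Thus $r\geq3$, and $u$ is holomorphic or antiholomorphic. An orientation reversing mapping class acts antiholomorphically on $\T$, so up to orientation $u$ is holomorphic. Its complex rank is at least two, and Lemma \ref{borel} gives (2).

Finally, the two cases are exclusive. If a morphism $T\to\M_{g,n}$ has fibered monodromy, then it contracts the general fibers of a pencil by Lemma \ref{borel}, and so its image has dimension at most one.
\end{proof}

We will use the theorems of Parshin and Arakelov in the form given by Imayoshi and Shiga \cite{IS}. Over a smooth algebraic curve $C$, there are only finitely many non-isotrivial families of type $(g,n)$. Moreover, two nonconstant holomorphic maps $\widetilde C\to\T$ that are equivariant for the same homomorphism coincide.

\begin{proof}[Proof of Theorem \ref{finite}]
Choose a smooth curve $C\subset T$ such that $\pi_1(C)\to\pi_1(T)$ is surjective \cite{GM}. A homomorphism $\rho$ as in the statement is determined by its restriction to $\pi_1(C)$. By Theorem \ref{main}, this restriction is, up to orientation, the monodromy of an algebraic family over $C$. The family is not isotrivial, since its monodromy is infinite. This proves the finiteness.

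Let $\bar k$ be the algebraic closure of $k$ in $\C$. A family of curves over $T$ spreads out to a family over $T_{\bar k}\times V$, where $V$ is an irreducible variety over $\bar k$. Since $V(\C)$ is connected, the restrictions to the subvarieties $T\times\{v\}$ have conjugate monodromy. It suffices to take $v\in V(\bar k)$.
\end{proof}

Let $\Delta_g\subset\G_g$ be the centralizer of a hyperelliptic involution $\sigma$, and let $\cH_g$ be the moduli stack of hyperelliptic curves.

\begin{corollary}
Let $g\geq2$. A non-elementary homomorphism $\rho:\pi_1(T)\to\Delta_g$ that is not fibered is induced, up to orientation, by a morphism $T\to\cH_g$.
\end{corollary}
\begin{proof}
We may assume that there is a nonconstant equivariant holomorphic map $u:\widetilde T\to\T$. The map $\sigma\circ u$ is also $\rho$-equivariant. By rigidity, the two maps agree over a general complete intersection curve in $T$, and hence everywhere. So $u$ takes values in the fixed locus of $\sigma$.
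\end{proof}

\section{Reducible monodromy and characteristic classes}
In this section, $\rho:\pi_1(T)\to\G_{g,n}$ is an arbitrary homomorphism.

\begin{theorem}\label{reducible}
There are a connected finite \'etale cover $T'\to T$ and a multicurve on $S$, possibly empty, such that $\rho(\pi_1(T'))$ preserves each curve, its two sides, and each complementary component $S_j$. They can be chosen so that each induced homomorphism $\rho_j$ from $\pi_1(T')$ to the mapping class group of $S_j$ is of one of the following types.
\begin{enumerate}
\item The image of $\rho_j$ is trivial or infinite cyclic.
\item $\rho_j$ factors through $\pi_1^\orb(B)$ for a pencil $T'\to B$ with hyperbolic base orbifold.
\item Up to orientation, $\rho_j$ is the monodromy of an algebraic family of pointed curves over $T'$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\pi_1(T')=\rho^{-1}(\G[3])$ and a maximal multicurve invariant under its image. By the facts recalled in Section \ref{mcg}, the image of each $\rho_j$ is torsion free. By maximality, it preserves no nonempty multicurve on $S_j$. If it is virtually cyclic, we are in case (1). Otherwise it is non-elementary, and Theorem \ref{main} applies. In the fibered case, $\rho_j$ is trivial on the general fiber and so factors through $\pi_1^\orb(B)$ by \eqref{orb}. This group is not virtually abelian, so the orbifold is hyperbolic.
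\end{proof}

Let $\kappa_i\in H^{2i}(\G_{g,n},\Q)$, for $i\geq1$, be the Miller--Morita--Mumford classes, normalized as in \cite{AC}.

\begin{corollary}
For every homomorphism $\rho:\pi_1(T)\to\G_{g,n}$, the class $\rho^*\kappa_i\in H^{2i}(T,\Q)$ is a rational combination of classes of algebraic cycles. In particular, this holds for every oriented surface bundle over $T$ with closed fibers of genus at least two.
\end{corollary}
\begin{proof}
By pushing forward, it suffices to prove this on the cover $T'$ of Theorem \ref{reducible}. The classes $\kappa_i$ extend to $\overline\M_{g,n}$ and are additive under the clutching maps \cite{AC}. Restricting to a punctured neighborhood of the boundary stratum of the multicurve, we obtain
$$\rho^*\kappa_i=\sum_j\rho_j^*\kappa_i\quad\text{in }H^{2i}(T',\Q).$$
In case (1), the class $\rho_j^*\kappa_i$ is pulled back from a circle and vanishes. In case (2), it is pulled back from $H^{2i}(\pi_1^\orb(B),\Q)=H^{2i}(B,\Q)$, so it is zero or a multiple of the class of a fiber. In case (3), it is, up to sign, the pullback of an algebraic class along a morphism. This completes the proof.
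\end{proof}

\begin{thebibliography}{99}

\bibitem{Ara}
D.~Arapura:
{\em Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997), 563--597.

\bibitem{AC}
E.~Arbarello and M.~Cornalba:
{\em Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves}, J. Algebraic Geom. 5 (1996), 705--749.

\bibitem{Bor}
A.~Borel:
{\em Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem{CT}
J.~Carlson and D.~Toledo:
{\em Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989), 173--201.

\bibitem{CS}
K.~Corlette and C.~Simpson:
{\em On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

\bibitem{CG}
M.~Cornalba and P.~Griffiths:
{\em Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. 28 (1975), 1--106.

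\bibitem{DM}
G.~Daskalopoulos and C.~Mese:
{\em Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021), 791--916.

\bibitem{DM2}
G.~Daskalopoulos and C.~Mese:
{\em Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem{DW}
G.~Daskalopoulos and R.~Wentworth:
{\em Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003), 941--975.

\bibitem{EK}
C.~Earle and I.~Kra:
{\em On sections of some holomorphic families of closed Riemann surfaces}, Acta Math. 137 (1976), 49--79.

\bibitem{GM}
M.~Goresky and R.~MacPherson:
{\em Stratified Morse theory}, Springer-Verlag, 1988.

\bibitem{Gros}
E.~Grossman:
{\em On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) 9 (1974), 160--164.

\bibitem{Gro}
A.~Grothendieck:
{\em Brief an G.~Faltings}, in Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. 242 (1997), 49--58.

\bibitem{Hain}
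R.~Hain:
{\em Rational points of universal curves}, J. Amer. Math. Soc. 24 (2011), 709--769.

\bibitem{Hu}
J.~Hubbard:
{\em Sur la non-existence de sections analytiques \`a la courbe universelle de Teichm\"uller}, C. R. Acad. Sci. Paris S\'er. A-B 274 (1972), A978--A979.

\bibitem{IS}
Y.~Imayoshi and H.~Shiga:
{\em A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic Functions and Moduli II, MSRI Publ. 11 (1988), 207--219.

\bibitem{Iv}
N.~Ivanov:
{\em Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{JY}
J.~Jost and S.-T.~Yau:
{\em Harmonic mappings and K\"ahler manifolds}, Math. Ann. 262 (1983), 145--166.

\bibitem{KS}
N.~Korevaar and R.~Schoen:
{\em Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997), 333--387.

\bibitem{Loj}
S.~{\L}ojasiewicz:
{\em Introduction to complex analytic geometry}, Birkh\"auser, 1991.

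\bibitem{LPT}
F.~Loray, J.~V.~Pereira, and F.~Touzet:
{\em Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016), 263--308.

\bibitem{LW}
M.~Luo and T.~Watanabe:
{\em The section conjecture for generic pointed curves}, arXiv:2610.24986.

\bibitem{MP}
J.~McCarthy and A.~Papadopoulos:
{\em Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989), 133--166.

\bibitem{Mum}
D.~Mumford:
{\em The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem{Sag}
N.~Sagman:
{\em A factorization theorem for harmonic maps}, J. Geom. Anal. 31 (2021), 11714--11740.

\bibitem{Sam}
J.~Sampson:
{\em Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. (4) 11 (1978), 211--228.

\bibitem{St}
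K.-T.~Sturm:
{\em Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.

\bibitem{Tot}
B.~Totaro:
{\em The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000), 611--624.

\bibitem{Wat}
T.~Watanabe:
{\em On the sections of universal hyperelliptic curves}, arXiv:1609.04124.

\end{thebibliography}
\end{document}
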